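# The forced pendulum equation can be degenerate

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $a>0$, $c\in\mathbb R$ and $T>0$ we construct a real-analytic $T$-periodic forcing $p$ for which the $T$-periodic solutions of $\ddot x+c\dot x+a\sin x=p(t)$ foliate the $(t,x)$-plane. The interval of mean values for which periodic solutions exist then reduces to a point. This solves the degeneracy problem for the forced pendulum, which goes back to Castro (1980). Any finite number of harmonics of $p$ can be prescribed. For $c=0$ the equation has no stable periodic solution of any period and no subharmonic solution.

## 1. Introduction

Consider
$$\ddot x+c\dot x+a\sin x=p(t),\qquad a>0,\quad c\in\mathbb R, \tag{1}$$
with $p$ continuous and $T$-periodic. Periodicity of a solution always refers to the real function $x$, not to its class modulo $2\pi$.

For $\tilde p$ of mean zero, let $I(\tilde p)$ be the set of $s\in\mathbb R$ for which (1) with $p=\tilde p+s$ has a $T$-periodic solution. This set is a nonempty compact interval [4, 5]. The equation is *degenerate* if $I(\tilde p)$ is a single point.

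The **degeneracy problem** asks whether this ever happens. It goes back to Castro [4]; see [2] and Mawhin's survey [7]. Amster [1] calls it "one of the most famous open problems concerning the pendulum equation".

### Previous results

* Nondegeneracy holds for an open dense set of forcings (Mawhin and Willem [8]; see also [2, 7]).
* Ortega and Tarallo [12] showed that the periodic solutions of a degenerate equation form a continuous ordered family.
* Such a family is the exceptional alternative in Ureña's theorem [14, Proposition 4.3]. Between two ordered periodic solutions there is either such a family or a periodic solution that is unstable in both time directions.
* Ortega [9] constructed forcings with arbitrarily many geometrically distinct periodic solutions.
* For $c=0$ and almost every forcing of mean zero, in the sense of prevalence, there are subharmonics of every large order (Boscaggin, Ortega and Zanolin [3]). If $a\le(\pi/T)^2$, there is also a stable $T$-periodic solution for almost every such forcing (Ortega [10]). Ortega [11] gave examples with exactly two $T$-periodic solutions, both unstable.

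To my knowledge, the degeneracy problem had not been decided for any value of $(a,c,T)$. We settle it for all of them.

### New results

Write $\hat p(n)=\frac1T\int_0^Tp(t)e^{-2\pi int/T}dt$.

**Theorem 1.** *Let $a>0$, $c\in\mathbb R$, $T>0$ and $p_1,\dots,p_N\in\mathbb C$. There are a real-analytic $T$-periodic function $p:\mathbb R\to\mathbb R$ with $\hat p(n)=p_n$ for $1\le n\le N$, and a real-analytic function $X:\mathbb R^2\to\mathbb R$, such that every $X(\cdot,\theta)$ solves (1) and*
$$X(t+T,\theta)=X(t,\theta),\qquad X(t,\theta+2\pi)=X(t,\theta)+2\pi,\qquad \partial_\theta X>0 .$$

**Corollary 2.** *Let $p$ be as in Theorem 1 and let $\bar p$ be its mean.*

1. *$I(p-\bar p)=\{\bar p\}$, so the equation is degenerate. The functions $X(\cdot,\theta)$ are its only periodic solutions, of any period.*
2. *If $c=0$, then $\bar p=0$ and every other solution is unbounded both in the future and in the past. In particular, no periodic solution is Lyapunov stable.*
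3. *If $c>0$, every periodic solution is Lyapunov stable in the future, and none is asymptotically stable.*

Thus no condition on finitely many harmonics guarantees nondegeneracy. "Almost every" cannot be replaced by "every" in [3] or [10], even for analytic forcings. The exceptional alternative in [14] cannot be dropped for the damped pendulum.

The construction is not explicit, and it does not decide whether a trigonometric polynomial can be a degenerate forcing.

### Idea of the proof

We drive the pendulum so that it rotates very fast and then unwinds in a very short time. Periodic solutions correspond to the zeros of an analytic function $B(\theta)$ of the initial angle, and we must make $B$ vanish identically.

The forcing acts on the $n$-th Fourier coefficient of $B$ with a strength that is exponentially small in $n$. We therefore work at the edge of the domain of holomorphy of $B$. We use corrections of the forcing that are singular on a compact set $K$ of complex times and on its mirror image. The edge is reached when movable singularities of the solutions touch $K$. Their monodromy can be computed exactly, which gives estimates with no loss of derivatives. Schauder's theorem then determines the correction and the set $K$ together.

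Ortega [9] already used rotating solutions as a source of continua. The logarithmic expansions of Section 5 are a form of the classical psi-series [6]. Passing to a model equation near a complex singularity is familiar from Lazutkin's work on separatrix splitting.

### Conventions

By rescaling time we assume $T=2\pi$. Throughout, $\varepsilon>0$ is sufficiently small and
$$\mu=\varepsilon^3,\qquad R=\mu^{-4},\qquad H=\log\frac{4}{a\mu^2}.$$
Constants in $O(\cdot)$ are independent of $\varepsilon$ and of the pair $(m,\phi)$ introduced below. We use without comment that a bound on a holomorphic map gives bounds on its derivatives in smaller domains. We write $F^*(\tau)=\overline{F(\bar\tau)}$.

The symbol $\|\cdot\|$ denotes the $C^{1,1/2}$ norm with respect to real variables. We use three standard facts, valid for $0<\alpha<1$.

* **(F1)** A closed rectangle, or the closure of its exterior, has a linear extension operator to $\mathbb C$ that is bounded in each $C^{1,\alpha}$ (Whitney; see [13, Ch. VI]).
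* **(F2)** The Cauchy transform $\mathcal C\nu(\tau)=\frac1\pi\iint\frac{\nu(\sigma)}{\tau-\sigma}\,d^2\sigma$ is bounded from $C^\alpha$ functions supported in a fixed disc to $C^{1,\alpha}(\mathbb C)$. It is the unique solution of $\bar\partial q=\nu$ vanishing at infinity [15, Ch. I].
* **(F3)** The projection $\Pi_+$ onto the Fourier modes $e^{in\xi}$, $n\ge1$, is bounded on $2\pi$-periodic $C^{1,\alpha}$ functions on a horizontal line. A function in its range extends holomorphically to the half-plane above the line, with comparable $C^{1,\alpha}$ norm (Privalov; see [16]).

## 2. A family of trial forcings

We use the time coordinate
$$\tau=\frac2\mu\tan\frac t2,\qquad dt=\mu g\,d\tau,\qquad g(\tau)=\frac1{1+\mu^2\tau^2/4}.$$
The real time circle becomes $\mathbb R\cup\{\infty\}$, and $e^{it}$ is a Möbius function of $\tau$. Dots denote $d/dt$ and primes denote $d/d\tau$. Identifying $\mathbb C$ with $\mathbb R^2$, put
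$$S=\mathbb R\times[-2,-1],\qquad Q=[-3\pi,3\pi]\times[-2,-1],\qquad K_0=[-2\pi,2\pi]\times[-3,-2].$$

Let $\mathcal B$ be the set of pairs $(m,\phi)$ such that:

* $m$ is a $2\pi$-periodic function on the line $\operatorname{Im}\xi=-2$, with $\Pi_+m=m$ and $\|m\|\le\varepsilon$;
* $\phi:Q\to\mathbb C$ satisfies $\|\phi-\mathrm{id}\|\le\varepsilon^{1/2}$.

This set is convex, and compact in the $C^1$ topology. We attach a forcing to each of its elements.

**The singular set.** Using (F1) and a fixed cutoff, extend $\phi$ to a map $\Phi:\mathbb C\to\mathbb C$ that is the identity outside a fixed disc and satisfies $\|\Phi-\mathrm{id}\|=O(\varepsilon^{1/2})$. It is a diffeomorphism. Put $K=\Phi(K_0)$, and let $K^*$ be the mirror image of $K$ in the real axis.

**The model correction.** Extend $m$ holomorphically upwards. Extend it downwards by the rule
$$m(\xi-ir)=3m(\xi+ir)-2m(\xi+2ir)\qquad(\operatorname{Im}\xi=-2,\ r>0),$$
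multiplied by a fixed cutoff in $r$ that equals $1$ near $r=0$ and vanishes for $r\ge1$. The extension has norm $O(\varepsilon)$ and mean zero on every horizontal line.

Let $\chi(x)=\max(0,1-|x|/2\pi)$, so that
$$\sum_k\chi(x+2\pi k)=1,\qquad \sum_k(x+2\pi k)\chi(x+2\pi k)=0 .$$
Then $\nu_0=\chi(\operatorname{Re}\tau)\,\bar\partial m$ is supported in $K_0$, and $\iint\nu_0=\iint\tau\nu_0=0$. Put $q_0=\mathcal C\nu_0$.

Let $\xi\in S$, and let $\Gamma$ be a clockwise rectangle enclosing $K_0$ and avoiding $\xi+2\pi\mathbb Z$. Then
$$-\oint_\Gamma q_0\cot\frac{\tau-\xi}2\,d\tau-4\pi i\sum_{\xi+2\pi k\text{ inside }\Gamma}q_0(\xi+2\pi k)=-4\pi i\,m(\xi). \tag{2}$$
Indeed, by the Cauchy–Pompeiu formula the left side equals
$$2i\iint_{\mathbb C}\nu_0\cot\frac{\tau-\xi}2\,d^2\tau=2i\iint_{\mathbb C/2\pi\mathbb Z}\bar\partial m\,\cot\frac{\tau-\xi}2\,d^2\tau .$$
The same formula on the cylinder, at both ends of which $m$ vanishes, gives (2).

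**The actual correction.** Fix smooth functions $\omega_0,\omega_1$ supported in $|\tau+5i/2|<1/4$, with $\iint\tau^j\omega_k=\delta_{jk}$ for $j,k\in\{0,1\}$. Set
$$\nu=\nu_0\circ\Phi^{-1}-\sum_{j=0}^1\omega_j\iint\tau^j\,(\nu_0\circ\Phi^{-1})\,d^2\tau,\qquad q=\mathcal C\nu .$$
A change of variables shows that the two integrals are $O(\varepsilon^{3/2})$. The function $q$ is holomorphic off $K$, and $\|q\|=O(\varepsilon)$. Since $\iint\nu=\iint\tau\nu=0$, we also have $q(\tau)=O(\varepsilon(1+|\tau|)^{-3})$.

The function
$$\bar\partial(q\circ\Phi)=(\partial q\circ\Phi)\,\bar\partial\Phi+(\nu\circ\Phi)\,\overline{\partial\Phi}$$
is supported in a fixed disc and differs from $\nu_0$ by $O(\varepsilon^{3/2})$ in $C^{1/2}$. By (F2),
$$\|q\circ\Phi-q_0\|=O(\varepsilon^{3/2}),\qquad\text{and hence}\qquad \sup|q-q_0|=O(\varepsilon^{3/2}). \tag{3}$$

Let $\psi$ be the holomorphic function on the simply connected domain $\hat{\mathbb C}\setminus K$ with $\psi''=iq$ and $\psi(\infty)=0$. Put $\Psi=\psi+\psi^*$. This function is real on the real time circle, and off $K\cup K^*$,
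$$\Psi=O\big(\varepsilon(1+|\tau|)^{-1}\big),\qquad \Psi'=O\big(\varepsilon(1+|\tau|)^{-2}\big). \tag{4}$$

**The forcing.** Fix distinct points $t_0,\dots,t_{2N}$ of the real time circle at which $|\tau|>3R$. For $0<\rho<1$ define
$$P=P_0+\Psi,\qquad P_0=\frac{\tau}{1+\mu^{14}\tau^2}+\sum_{j=0}^{2N}\lambda_j\frac{1-\rho^2}{1-2\rho\cos(t-t_j)+\rho^2}.$$
The real numbers $\lambda_j$ are determined by the conditions
$$\hat P(0)=0,\qquad (icn-n^2)\hat P(n)=p_n\quad(1\le n\le N).$$
This is possible because the matrix $(\rho^{|n|}e^{-int_j})_{|n|\le N,\,0\le j\le 2N}$ is invertible, also for $\rho=1$. For fixed $\varepsilon$, the $\lambda_j$ stay bounded as $\rho\to1$, uniformly on $\mathcal B$.

The Poisson kernels are rational in $\tau$, and they tend to zero uniformly on the complex disc $|\tau|\le2R$ as $\rho\to1$. We can therefore fix $\rho$, independently of $(m,\phi)$, so that $P_0$ is holomorphic on this disc and
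$$P_0(\tau)=\tau+O(\mu^2)\qquad(|\tau|\le2R). \tag{5}$$

Our forcing is
$$p=\ddot P+c\dot P+s,$$
where the real constant $s$ is chosen in the next section. It is real-analytic and $2\pi$-periodic, and it has the prescribed harmonics. With $x=P+y$, equation (1) becomes
$$\ddot y+c\dot y=s-a\sin(y+P). \tag{6}$$

## 3. Averaging and the bifurcation function

Fix a constant $C_0$, and let $\eta\in\mathbb C$ satisfy $|\operatorname{Im}\eta|\le H+C_0$. Call a path in the $\tau$-sphere *admissible for $\eta$* if it avoids $K\cup K^*$ and consists of at most $C_0$ pieces of the following kinds:

* **(a)** an arc of the real circle in $|\tau|\ge R$, or part of a segment $[\pm R,\pm R-i\ell]$ with $|\ell-\operatorname{Im}\eta|\le C_0$;
* **(b)** a horizontal or vertical segment in $|\operatorname{Re}\tau|\le R$ on which $|\operatorname{Im}(\eta+\tau)|\le C_0$.

**Lemma 3.** *Let $s\in\mathbb C$, $|s|\le1$. Suppose that $|y-\eta|\le C_0$ and $|\dot y|\le C_0$ at the start of an admissible path. Then the solution of (6) continues along the path, and $(y,\dot y)$ differs by $O(\mu)$ from the solution of $\ddot y+c\dot y=s$ with the same initial data.*

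*Proof.* The path has bounded length in the variable $t$. It suffices to show that $\int\sin(y+P)\,dt=O(\mu)$ over any initial part on which $y-\eta$ and $\dot y$ are bounded by a given constant. Indeed, $\dot y+cy-st$ is then constant up to $O(\mu)$. This gives the asserted estimate on that part, and a continuity argument extends it to the whole path.

A piece of type (a) has $t$-length $O(\mu^3)$, and the integrand on it is $O(e^H)=O(\mu^{-2})$. A vertical piece of type (b) has $t$-length $O(\mu)$, and the integrand on it is bounded.

On a horizontal piece of type (b) we must estimate
$$\int e^{\pm i(\eta+\tau)}G_\pm\,d\tau,\qquad G_\pm=\mu g\,e^{\pm i(y-\eta+P-\tau)}.$$
The functions $g$, $y-\eta$ and $P-\tau$ have supremum and total variation $O(1)$, the last by (4) and (5). So $G_\pm$ has supremum and total variation $O(\mu)$. One integration by parts finishes the proof. ∎

Let $\mathcal P$ be the Poincaré map of (6) from $t=0$ to $t=2\pi$, acting on $(y,v)=(y,\dot y)$.

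For the linear equation $\ddot y+c\dot y=s$, the displacement of $(0,v)$ after one period is an invertible linear function of $(v,s)$, since a periodic solution must have $s=0$ and $v=0$. By Lemma 3 and the contraction principle, the equation $\mathcal P(0,v)=(0,v)$ has a unique small solution $(v,s)$. It is $O(\mu)$, and it is real by uniqueness. **We fix this value of $s$.**

For $|\operatorname{Im}y|<3$ and $|v|<1$ we now have
$$\mathcal P(y,v)-(y,v)=(\alpha_1v,\alpha_2v)+O(\mu), \tag{7}$$
where $\alpha_1=\int_0^{2\pi}e^{-ct}dt>0$ and $\alpha_2=e^{-2\pi c}-1$. Hence there are unique holomorphic $2\pi$-periodic functions $v_*,B=O(\mu)$ on $|\operatorname{Im}\theta|<2$ with
$$\mathcal P(\theta,v_*(\theta))=(\theta,\,v_*(\theta)+B(\theta)). \tag{8}$$
They are real for real $\theta$, and $B(0)=0$. Our goal is to choose $(m,\phi)$ so that $B\equiv0$.

## 4. The mismatch function

### Liouville variables

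Put $\log(-2)=\log2+i\pi$ and
$$u=\log(-2)-H-ix+2\log g,\qquad \gamma=c\mu g-\frac{g'}g,\qquad \beta=\Big(\frac{a\mu^2g^2}2\Big)^2 .$$
Let $\mathcal D=\partial_\tau^2+\gamma\partial_\tau$. We have $\ddot x+c\dot x=(\mu g)^{-2}\mathcal Dx$ and $e^u=-\frac12a\mu^2g^2e^{-ix}$. So (1) becomes
$$u''+\gamma u'=e^u-\beta e^{-u}+f,\qquad f=-i\mathcal DP-i\mu^2g^2s+2\mathcal D\log g. \tag{9}$$

Let
$$\mathcal R=(-25,25)\times(-5,1),\qquad \mathcal R_0=\mathcal R\setminus\big([-7,7]\times[-\tfrac72,-\tfrac{15}8]\big).$$
The set $\mathcal R_0$ avoids $K\cup K^*$. For $\tau\in\mathcal R$ and small complex $\mu$, the functions $\gamma$ and $\beta$ are holomorphic in $(\tau,\mu)$ and vanish at $\mu=0$.

On $\mathcal R\setminus K$, the function $f$ equals $q-q^*-i\gamma\psi'$ plus a function that is holomorphic and $O(\mu)$ on a fixed neighbourhood of $\overline{\mathcal R}$.

Outside $K_0$, the differential of $\psi'\circ\Phi$ is $i(q\circ\Phi)\,d\Phi$, so $\|\psi'\circ\Phi\|=O(\varepsilon)$ there. Extend $\psi'\circ\Phi$ by (F1) and compose with $\Phi^{-1}$. This extends $f$ to all of $\mathcal R$. The extension is holomorphic off $K$ and satisfies
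$$\|f-(q-q^*)\|=O(\mu),\qquad\|f\|=O(\varepsilon)\qquad\text{on }\mathcal R. \tag{10}$$

The limit equation $u''=e^u$ has the first integral $E=\frac12u'^2-e^u+\frac12$. On the level $E=0$ it has the solutions $U(\tau-\xi)$, where
$$U(r)=-\log\big(2\sin^2\tfrac r2\big),\qquad U'(r)=-\cot\tfrac r2 .$$
They are singular at $\tau\in\xi+2\pi\mathbb Z$. For $\operatorname{Im}r<0$ we use the branch
$$U(r)=\log(-2)-ir-2\log(1-e^{-ir}).$$

Take the base point $b=-4i$. We describe Cauchy data $(u,u')$ at $b$ by the coordinates $(\xi,E)$, where $u=U(b-\xi)$ and $u'$ is close to $U'(b-\xi)$. For $\operatorname{Im}\xi>-7/2$, the function $iU'(b-\xi)$ is bounded and its real part has a positive lower bound. So these are holomorphic coordinates, with uniform bounds, for $\operatorname{Im}\xi>-7/2$ and small $|E|$. The shift $\xi\mapsto\xi+2\pi$ corresponds to $u\mapsto u+2\pi i$, that is, to $y\mapsto y-2\pi$.

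### The outer problem

Let $C_\pm$ be the polygonal path
$$\pm\infty\ \to\ \pm R\ \to\ \pm R-i\ell\ \to\ -i\ell\ \to\ b ,$$
whose first piece is real. The depth $\ell$ is specified in the next proof.

**Lemma 4.** *On the domain*
$$-\tfrac52<\operatorname{Im}\xi_-<H+2,\qquad|\xi_+-\xi_-|<\tfrac14$$
*there are holomorphic functions $Y,E_-,E_+$ of $(\xi_-,\xi_+)$ with the following property. The solution with $(y,\dot y)=Y$ at $\tau=\infty$, continued along $C_\pm$, reaches $b$ with coordinates $(\xi_\pm,E_\pm)$. Moreover,*
$$E_\pm=O(\varepsilon),\qquad E_+(\xi,\xi)-E_-(\xi,\xi)=O(\varepsilon^2), \tag{11}$$
*and $Y=(iH-\xi_-,0)+O(\varepsilon+|\xi_+-\xi_-|)$. Adding $2\pi$ to both variables leaves $E_\pm$ unchanged and subtracts $(2\pi,0)$ from $Y$.*

*Proof.* Let $\eta_\pm$ be the value at $t=0$ of the solution of $\ddot y+c\dot y=0$ with data $Y$ at $t=\pm\pi$. The linear map $Y\mapsto(\eta_-,\eta_+)$ is invertible. We parametrize $Y$ by $\zeta_\pm=iH-\eta_\pm$, in the range
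$$-3<\operatorname{Im}\zeta_\pm<H+3,\qquad|\zeta_+-\zeta_-|<1 .$$

Take any $\ell$ within distance $1$ of $\operatorname{Im}\eta_-+10$. Then $6\le\ell=O(\log(1/\mu))$. Up to the point $-i\ell$, both paths are admissible for $\eta_-$. Put $w=\log(-2)-H-iy$. Since $s=O(\mu)$, Lemma 3 gives
$$w(-i\ell)=\log(-2)+i\zeta_\pm+O(\mu\ell),\qquad w'(-i\ell)=O(\mu).$$

On the last segment $[-i\ell,b]$ we have
$$\mathcal Dw=g^2e^{w-iP}-\tfrac14a^2\mu^4g^2e^{-w+iP}-i\mu^2g^2s .$$
As long as $w-i\zeta_\pm$ and $w'$ are bounded, the first term on the right is $O(e^{-|\tau|})$ and the second is $O(\mu^4e^H)=O(\mu^2)$. Therefore
$$w''=e^{w-i\tau-i\Psi}+O(\mu).$$

We compare $w$ with the solution $w_\zeta$, on the ray from $-i\infty$ to $b$, of
$$w_\zeta(\tau)=\log(-2)+i\zeta+\int_{-i\infty}^\tau(\tau-\sigma)\,e^{w_\zeta(\sigma)-i\sigma-i\Psi(\sigma)}\,d\sigma .$$
While $w_\zeta-i\zeta$ is bounded, the integrand and its Lipschitz constant in $w_\zeta$ are $O(|\sigma|e^{-\operatorname{Im}\zeta-|\sigma|})$. This bound is integrable, uniformly for $\operatorname{Im}\zeta>-3$.

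For $\Psi=0$ the solution is $U(\tau-\zeta)+i\tau$. Contraction near $-i\infty$ and Gronwall's inequality show that $w_\zeta$ exists on the whole ray and is holomorphic in $\zeta$. They also show that it is $O(\varepsilon)$-close in $C^1$ to this explicit solution.

For $\zeta=\zeta_\pm$, the part of the integral below $-i\ell$ is $O(\ell\mu^2)$. So $w$ satisfies the same integral equation on $[-i\ell,b]$ up to an error $O(\mu\ell^2)=O(\varepsilon^2)$, and likewise after one differentiation. By Gronwall's inequality, $w$ reaches $b$ and is $O(\varepsilon^2)$-close in $C^1$ to $w_{\zeta_\pm}$.

Since $u=w-iP+2\log g$, the coordinates at $b$ have the form
$$(\xi_\pm,E_\pm)=\Lambda(\zeta_\pm)+O(\varepsilon^2),\qquad \Lambda(\zeta)=(\zeta,0)+O(\varepsilon),$$
with the *same* holomorphic map $\Lambda$ for both signs. By deformation of paths the result does not depend on $\ell$ in the allowed range. Hence it is holomorphic in $(\zeta_-,\zeta_+)$.

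The map $(\zeta_-,\zeta_+)\mapsto(\xi_-,\xi_+)$ is $O(\varepsilon)$-close to the identity, so it can be inverted on the stated domain. If $\xi_+=\xi_-$, then $\zeta_+-\zeta_-=O(\varepsilon^2)$. All the assertions follow. ∎

### Definition of the mismatch

Let $\Gamma_0$ be the clockwise boundary of $[-8,8]\times[-4,-7/4]$, based at $b$. It encloses $K$.

Let $-3/2<\operatorname{Im}\xi<H+2$. Then $U(\cdot-\xi)$ is holomorphic on and inside $\Gamma_0$. There $e^U$ and $U'$ are bounded, and $\beta e^{-U}=O(\mu^2)$. So for $E=O(\varepsilon)$, continuation of (9) along $\Gamma_0$ defines a holomorphic map
$$\mathcal H(\xi,E)=(\xi,0)+O(\varepsilon).$$

Define $\xi_+=\xi_+(\xi)$ and the **mismatch** $M(\xi)$ by
$$\mathcal H\big(\xi,E_-(\xi,\xi_+)\big)=\big(\xi_+,\,E_+(\xi,\xi_+)+M(\xi)\big). \tag{12}$$
The first component determines $\xi_+=\xi+O(\varepsilon)$ by contraction, and the second defines $M$. This function is holomorphic and $2\pi$-periodic on $-3/2<\operatorname{Im}\xi<H+2$.

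**Lemma 5.** *On $|\operatorname{Im}\xi-H|<1$ there is a holomorphic function $\theta(\xi)=iH-\xi+O(\varepsilon)$, with $\theta(\xi+2\pi)=\theta(\xi)-2\pi$, such that*
$$M(\xi)=-\mu\,(1+O(\varepsilon))\,B(\theta(\xi)).$$

*Proof.* Take the solution with data $Y(\xi,\xi_+(\xi))$ at $t=\pi$ and continue it in real time. Let $Y_0=(\theta,v_0)$ be its data at $t=0$. By Lemma 3, $Y_0=(iH-\xi,0)+O(\varepsilon)$.

Let $\mathcal V$ denote continuation of $(y,\dot y)$ along $0\to8\to8-4i\to b$. This path has $t$-length $O(\mu)$, so $\mathcal V=\mathrm{id}+O(\mu)$ for $|\operatorname{Im}y|<3$, $|\dot y|<1$.

Here $\ell$ is bounded. Slide the last segment of $C_\pm$ to $\operatorname{Re}\tau=\pm8$ and then raise the horizontal pieces to the real axis. This deforms $C_+$, through admissible paths, into the real half-line from $+\infty$ to $0$ followed by the path of $\mathcal V$. Likewise, $C_-$ followed by $\Gamma_0$ deforms into the real half-line from $-\infty$ to $0$ followed by the path of $\mathcal V$.

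The resulting data at $b$ are therefore $\mathcal VY_0$ and $\mathcal V\mathcal PY_0$. By (12) they have the same position, so
$$\mathcal V\mathcal PY_0-\mathcal VY_0=(0,d)$$
for some $d$. The two values of $u'(b)$ are $-i+O(\varepsilon)$, and they differ by $-i\mu g(b)d$. Hence $M=-\mu(1+O(\varepsilon))d$.

Since $D\mathcal V=I+O(\mu)$, we have
$$\mathcal PY_0-Y_0=\big(O(\mu)d,\ (1+O(\mu))d\big).$$
By (7) and (8), the same vector equals
$$(0,B(\theta))+\big((\alpha_1,\alpha_2)+O(\mu)\big)(v_0-v_*(\theta)).$$
The first component gives $v_0-v_*(\theta)=O(\mu)d$. The second then gives $B(\theta)=(1+O(\mu))d$. ∎

## 5. Monodromy at a movable singularity

We need to extend $M$ down to $\operatorname{Im}\xi=-2$. There the singularities of the solution touch $K$, and no loop passes between them and $K$. We will pass above the singularities and correct for their monodromy.

In this section, $\mu\in\mathbb C$, $f\in H^\infty(\mathcal R_0)$ and $F\in C([0,i])$ are *independent* small parameters, with supremum norms. Fix $z_0\in S$ with $|\operatorname{Re}z_0|\le5\pi$.

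For $z$ near $z_0$, consider (9) on the path that goes vertically from $z$ to $z+i$ and then straight to $\operatorname{Re}z_0$. On the vertical part, we take the forcing at $z+r$ to be $F(r)$ instead of $f(z+r)$. Put
$$\kappa(z)=2\gamma'(z)+2\gamma(z)^2,\qquad A=F(0)+\kappa(z).$$

**Lemma 6.** *There are $\delta\in(0,1/8)$ and a family of solutions $u_{z,h}$ on this path, singular at $z$, with the following properties. Their Cauchy data $\Theta(z,h)$ at $\operatorname{Re}z_0$ are bounded holomorphic functions of $(z,h,\mu,f,F)$ near $(z_0,\frac14,0,0,0)$. Moreover:*

1. *If $(\mu,f,F)=0$, then $u_{z,h}$ has $E=\frac12-2h$, and $u_{z,1/4}=U(\cdot-z)$ modulo $2\pi i$. The derivative of $\Theta$ in $(z,h)$ is invertible there.*
2. *Suppose that $\mathcal R_0$ contains the $\frac14$-neighbourhood of $[z,z+i]$ and that $F(r)=f(z+r)$. Continue $u_{z,h}$ back to $z+i\delta$, once counterclockwise around $|\tau-z|=\delta$, and out again. The result is $u_{z,\,h+2\pi iA}-4\pi i$.*

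*Proof.* Write $D=r\,d/dr$ and substitute
$$u(z+r)=\log\frac2{r^2}-\gamma(z)r+r^2W(r).$$
Then $u''=2r^{-2}+(D^2+3D+2)W$. Up to terms carrying a factor $r$,
$$\gamma u'=-\frac{2\gamma(z)}r-2\gamma'(z)-\gamma(z)^2+\cdots,\qquad e^u=\frac2{r^2}-\frac{2\gamma(z)}r+2W+\gamma(z)^2+\cdots .$$
The term $\beta e^{-u}$ carries a factor $r^2$. So the equation becomes
$$D(D+3)W=F(r)+\kappa(z)+rG .$$
Here $G$ is a polynomial of degree at most two in $(W,DW)$, whose coefficients are holomorphic functions of $(r,r^2W,z,\mu)$.

Put $V=(D+3)W$. On $(0,i\delta]$ we solve
$$V(r)=h+\int_{i\delta}^r\frac{F(\sigma)+\kappa(z)}\sigma\,d\sigma+\int_0^rG\,d\sigma, \tag{13}$$
where $W(r)=r^{-3}\int_0^r\sigma^2V(\sigma)\,d\sigma$ and $DW=V-3W$.

Use the norm $\sup|V(r)|/(1+\log(\delta/|r|))$. The maps $V\mapsto W$ and $V\mapsto DW$ are bounded in this norm, uniformly in $\delta$. On the ball of radius $10$, the last term of (13) has size and Lipschitz constant
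$$O\Big(\int_0^\delta\big(1+\log(\delta/r)\big)^2dr\Big)=O(\delta).$$
So for a fixed small $\delta$, and for $|h|\le1$ and $\sup|F+\kappa(z)|\le1$, the right side of (13) is a contraction of this ball. Its fixed point is holomorphic in the parameters.

Now let $(\mu,f,F)=0$. Then $W(0)=h/3$, and letting $r\to0$ gives
$$\tfrac12u'^2-e^u=-6W(0)=-2h .$$
Since $U(r)=\log(2/r^2)+r^2/12+\cdots$, the value $h=1/4$ gives $U$. This solution is regular on the path from $z+i\delta$ to $\operatorname{Re}z_0$. Hence the solutions for nearby parameters continue along that path and depend holomorphically on the parameters.

For $(\mu,f,F)=0$, the vector $\partial_z\Theta=-(u',e^u)$ is nonzero and tangent to the level set of $E$, while $\partial_h\Theta$ is transverse to it. This proves assertion 1.

For assertion 2, take $F(r)=f(z+r)$ on the disc $|r|\le\delta$. Solve (13) by the same contraction on the sector
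$$0<|r|\le\delta,\qquad \pi/2\le\arg r\le5\pi/2$$
of the logarithmic covering. Here we use continuous functions that are holomorphic in the interior, and take the integrals from $0$ along radii.

On the first ray the solution is the one already found. On the last ray, the first integral in (13) has gained $2\pi iA$. By uniqueness, the solution there is the one with parameter $h+2\pi iA$. Finally, $\log(2/r^2)$ has gained $-4\pi i$. ∎

For arbitrary small $(\mu,f,F)$, we call the map of Cauchy data
$$\Theta(z,h)\longmapsto\Theta(z,h+2\pi iA)$$
the **switch** at the singularity $z$. Here $u$ is taken modulo $2\pi i$. By assertion 1, both the switch and the point $z$ are holomorphic functions of the incoming data and of the parameters.

Under the hypotheses of assertion 2, passing from left to right above $z$ and applying the switch is the same as passing below $z$.

## 6. The mismatch at the edge of its domain

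Fix a smooth function $\chi_1$ of $\operatorname{Re}\xi$ that equals $1$ for $|\operatorname{Re}\xi|\le8$ and vanishes for $|\operatorname{Re}\xi|\ge9$.

**Proposition 7.** *For each $(m,\phi)\in\mathcal B$ there are a $2\pi$-periodic $C^{1,1/2}$ extension of $M$ to $S$ and a map $\phi^\sharp:Q\to\mathbb C$ with the following properties.*

1. *$\|\phi^\sharp-\mathrm{id}\|=O(\varepsilon)$.*
2. *The periodic function*
$$\widetilde M(\xi)=M(\xi)+4\pi i\sum_{k\in\mathbb Z}\big[\chi_1\cdot(q\circ\phi^\sharp-q\circ\phi)\big](\xi+2\pi k)$$
*satisfies $\|\widetilde M+4\pi i\,m\|=O(\varepsilon^{3/2})$ on $S$.*
3. *If $\phi^\sharp=\phi$, then $M$ is holomorphic in the interior of $S$.*
4. *$\phi^\sharp$ and $\widetilde M$ depend continuously on $(m,\phi)\in\mathcal B$, in the $C^{1,1/4}$ norm.*

*Proof.* **Step 1: a holomorphic map.** Fix $\xi_0\in S$ with $|\operatorname{Re}\xi_0|\le\pi$, and let $\xi$ vary in a small disc about $\xi_0$. All neighbourhoods in this proof are independent of $\varepsilon$, so finitely many such discs cover $S$ modulo $2\pi$.

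Let $\Gamma$ be the clockwise boundary, based at $b$, of
$$[\operatorname{Re}\xi_0-5\pi,\ \operatorname{Re}\xi_0+5\pi]\times[-4,0].$$
It lies in $\mathcal R_0$. It encloses $K$ and the five points $\xi+2\pi k$, $|k|\le2$.

Regard $\mathbf p=(E,\mu,f,F_{-2},\dots,F_2)$ as an independent small parameter, as in Section 5, and write $|\mathbf p|$ for its norm. Start at $b$ with coordinates $(\xi,E)$ and follow (9) along $\Gamma$. At each point $\operatorname{Re}\xi_0+2\pi k$ of the top side, apply the switch with $z_0=\xi_0+2\pi k$ and $F=F_k$.

Let $Z_k$ be the singularity used by the $k$-th switch. Let $(\Xi,\mathcal E)$ be the coordinates on returning to $b$, with the branch chosen so that $\Xi$ is near $\xi$. These are bounded holomorphic functions of $(\xi,\mathbf p)$, and
$$\Xi=\xi,\qquad\mathcal E=0,\qquad Z_k=\xi+2\pi k\qquad\text{at }\mathbf p=0. \tag{14}$$

If $\mu=0$, then $dE/d\tau=fu'$ along $\Gamma$. By Lemma 6(1), the $k$-th switch then changes $E$ by $(-4\pi i+O(|\mathbf p|))F_k(0)$. Consequently
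$$\mathcal E=E-\oint_\Gamma f\cot\frac{\tau-\xi}2\,d\tau-4\pi i\sum_{|k|\le2}F_k(0)+O(|\mu|+|\mathbf p|^2), \tag{15}$$
and the remainder is holomorphic in $(\xi,\mathbf p)$.

**Step 2: the actual parameters.** Now give $\mu$ and $f$ their actual values. Introduce unknowns $\xi_+,z_{-2},\dots,z_2$, and put
$$E=E_-(\xi,\xi_+),\qquad F_k(r)=f(z_k+r),$$
using the extension of $f$ to $\mathcal R$.

By (10), the map $z\mapsto f(z+\cdot)\in C([0,i])$ has $C^{1,1/2}$ norm $O(\varepsilon)$. With (11), this shows that $\mathbf p$ has $C^{1,1/2}$ norm $O(\varepsilon)$ as a function of $(\xi,\xi_+,z_{-2},\dots,z_2)$. We impose the equations
$$\xi_+=\Xi(\xi,\mathbf p),\qquad z_k=Z_k(\xi,\mathbf p)\quad(|k|\le2). \tag{16}$$

By (14), the right sides differ from $\xi$ and $\xi+2\pi k$ by $O(\varepsilon)$ in $C^{1,1/2}$. The contraction principle and the real implicit function theorem give a unique nearby solution, and
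$$\|\xi_+(\xi)-\xi\|+\sum_k\|z_k(\xi)-\xi-2\pi k\|=O(\varepsilon). \tag{17}$$
Define
$$M(\xi)=\mathcal E(\xi,\mathbf p)-E_+(\xi,\xi_+),\qquad \phi^\sharp(\xi+2\pi k)=z_k(\xi)\quad\text{for }\xi+2\pi k\in Q .$$

**Step 3: consistency.** Suppose that two of the discs overlap modulo $2\pi$. Their rectangles and switching points can be slid into each other within $\mathcal R_0$, at a fixed distance from $\xi+2\pi\mathbb Z$. This changes neither the final data nor the singularities.

There is one exception. If the centres have real parts near $\pi$ and $-\pi$, each rectangle encloses one singularity, with real part near $\pm5\pi$, that the other does not. Lemma 6(2) applies to this singularity. Passing above it with the switch is the same as passing below it, so it can be removed from the rectangle.

Thus a solution of either system (16) gives a solution of the other, the additional $z_k$ being found from its own contraction equation. By uniqueness, $M$ is well defined and periodic on $S$, and $\phi^\sharp$ is well defined on $Q$. Assertion 1 follows from (17).

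If $\operatorname{Im}\xi>-3/2$, Lemma 6(2) applies to all five singularities. Following $\Gamma$ with the switches is then the same as following $\Gamma_0$. So the new definition of $M$ agrees with (12).

**Step 4: the estimate.** In this step all errors are measured in the norm $\|\cdot\|$, as functions of $\xi$.

Along the solution of (16) we have $\|\mathbf p\|=O(\varepsilon)$. The remainder in (15) is a multiple of $\mu$ plus a holomorphic function vanishing to second order at $\mathbf p=0$. It therefore contributes $O(\varepsilon^2)$. By (11) and (17), also
$$E_-(\xi,\xi_+)-E_+(\xi,\xi_+)=O(\varepsilon^2).$$

By (10), we may replace $f$ by $q-q^*$ in the linear terms of (15), with error $O(\mu)$. The function $q^*$ is holomorphic on $\mathcal R$. By the residue theorem, its total contribution is
$$4\pi i\sum_k\big(q^*(z_k)-q^*(\xi+2\pi k)\big)=O(\varepsilon^2).$$
Hence
$$M(\xi)=-\oint_\Gamma q\cot\frac{\tau-\xi}2\,d\tau-4\pi i\sum_{|k|\le2}q(z_k(\xi))+O(\varepsilon^2).$$

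Where $\chi_1(\xi+2\pi k)=1$, passing from $M$ to $\widetilde M$ replaces $q(z_k)$ by $q(\Phi(\xi+2\pi k))$ exactly. Elsewhere, both arguments lie at a fixed distance from $K$, where $q$ is holomorphic and $O(\varepsilon)$. They differ by $O(\varepsilon^{1/2})$ in norm, so the same replacement costs $O(\varepsilon^{3/2})$. Therefore
$$\widetilde M(\xi)=-\oint_\Gamma q\cot\frac{\tau-\xi}2\,d\tau-4\pi i\sum_{|k|\le2}(q\circ\Phi)(\xi+2\pi k)+O(\varepsilon^{3/2}).$$
Assertion 2 now follows from (3) and (2).

**Step 5: holomorphy.** Suppose that $\phi^\sharp=\phi$, and let $\xi$ be an interior point of $S$. We claim that each segment $[z_k,z_k+i]$ misses $K$.

If $\xi+2\pi k\notin Q$, then $|\operatorname{Re}z_k|>9$ and the claim is clear. Otherwise $z_k=\Phi(\xi+2\pi k)$. Since $\Phi^{-1}$ is $C^1$-close to the identity, the function $r\mapsto\operatorname{Im}\Phi^{-1}(z_k+ir)$ is increasing. Its initial value is $\operatorname{Im}\xi>-2$, which proves the claim.

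Thus $z\mapsto f(z+\cdot)$ is holomorphic near each $z_k$. The system (16) is then holomorphic near its solution, so $\xi_+$, the $z_k$ and $M$ are holomorphic near $\xi$. This is assertion 3.

**Step 6: continuity.** Fix $\varepsilon$. On bounded subsets of $C^{1,1/2}$, uniform convergence implies convergence in $C^{1,1/4}$, and (F1)–(F3) hold for that exponent too. So $\Phi$, $q$ and $\psi$ depend continuously on $(m,\phi)$, and so does the extension of $\psi'$.

The numbers $\lambda_j$ solve a fixed invertible linear system. The quantities $s$, $E_\pm$, $\xi_+$ and $z_k$ are obtained from differential equations and uniform contractions with continuously varying data. Hence $\phi^\sharp$ and $\widetilde M$ vary continuously in the supremum norm. They are bounded in $C^{1,1/2}$, which gives assertion 4. ∎

## 7. Proof of Theorem 1

Restrict $\widetilde M$ to the line $\operatorname{Im}\xi=-2$, and consider the map
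$$(m,\phi)\longmapsto\Big(\frac1{4\pi i}\,\Pi_+\big(\widetilde M+4\pi i\,m\big),\ \phi^\sharp\Big).$$
By Proposition 7 and (F3), the first component has norm $O(\varepsilon^{3/2})$, and the second differs from the identity by $O(\varepsilon)$. For small $\varepsilon$, this is a continuous map of the compact convex set $\mathcal B$ into itself. Schauder's theorem gives a fixed point. At the fixed point,
$$\phi^\sharp=\phi,\qquad\widetilde M=M,\qquad\Pi_+M=0 .$$

Thus $M$ is periodic and holomorphic on $-2<\operatorname{Im}\xi<H+2$, and continuous up to the lower edge. Its Fourier series contains only the modes $e^{in\xi}$ with $n\le0$. As a function of $e^{-i\xi}$, it therefore extends holomorphically to the disc of radius $e^{H+2}$.

We show that $M\equiv0$. With $\theta(\xi)$ as in Lemma 5, the set where $\theta(\xi)$ is real is an analytic periodic graph close to $\operatorname{Im}\xi=H$. In the variable $e^{-i\xi}$, it bounds a Jordan domain $\Omega$ whose closure lies in that disc.

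Since $B$ is real on $\mathbb R$ and $B(0)=0$, Lemma 5 shows that $M$ vanishes at a point of $\partial\Omega$ and that
$$M(\partial\Omega)\subset\Sigma:=\{z:\ |\operatorname{Im}z|\le|\operatorname{Re}z|\}.$$

Suppose that $M$ is not constant. Then $M(\Omega)$ is open and bounded, and its boundary lies in $M(\partial\Omega)\subset\Sigma$. Each component of $\mathbb C\setminus\Sigma$ is unbounded and misses this boundary, so it misses $M(\Omega)$. Hence $M(\Omega)\subset\Sigma$.

Let $n\ge1$ be the order of the boundary zero. Along the rays entering $\Omega$ at that point, the limiting arguments of $M$ fill an interval of length $n\pi$. But the arguments of the nonzero points of $\Sigma$ form two disjoint arcs of length $\pi/2$. This is a contradiction. So $M$ is constant, and hence zero.

By Lemma 5, $B\equiv0$. By (8), for every real $\theta$ the solution $y(t,\theta)$ of (6) with data $(\theta,v_*(\theta))$ at $t=0$ is $2\pi$-periodic. Lemma 3 gives $y(t,\theta)=\theta+O(\mu)$ for $0\le t\le2\pi$ and $|\operatorname{Im}\theta|<2$. Hence $\partial_\theta y=1+O(\mu)>0$ for real $\theta$.

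The functions $p=\ddot P+c\dot P+s$ and $X(t,\theta)=P(t)+y(t,\theta)$ have all the stated properties. ∎

## 8. Proof of Corollary 2

Let $x$ solve (1) with forcing $p+\sigma$, where $\sigma\in\mathbb R$. Write $x(t)=X(t,\theta(t))$. Then
$$X_\theta\ddot\theta+\big(2X_{t\theta}+cX_\theta+X_{\theta\theta}\dot\theta\big)\dot\theta=\sigma. \tag{18}$$

If $x$ is $T$-periodic, so is $\theta$. Evaluating (18) at a maximum and at a minimum of $\theta$ gives $\sigma=0$. Thus $I(p-\bar p)=\{\bar p\}$.

In particular $p$ is not constant, because $I(0)=[-a,a]$. The period of any periodic solution of (1) is a period of $p$, hence commensurable with $T$. So $\theta$ is periodic whenever $x$ is.

From now on let $\sigma=0$, and put $J=X_\theta^2\dot\theta$. By (18),
$$\dot J=\Big(\frac{X_{\theta\theta}}{X_\theta}\dot\theta-c\Big)J. \tag{19}$$
So $\theta$ is either constant or strictly monotone. This proves assertion 1.

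Let $c=0$. Equation (1) gives
$$\frac d{dt}\int_0^{2\pi}X_tX_\theta\,d\theta=2\pi p(t),$$
so $\bar p=0$. Suppose that a nonconstant $\theta$ were bounded on a half-line. By monotonicity, $\dot\theta$ would be integrable there. By (19), $|J|$, and hence $|\dot\theta|$, would then have a positive lower bound, which is impossible. Every periodic solution is a limit, in initial data, of solutions with $\dot\theta(0)\ne0$, so it is unstable. This proves assertion 2.

Let $c>0$. Equation (19) reads $\dot J=-cJ+O(J^2)$. If $J(0)$ is small, then $J$ decays exponentially and $\theta$ moves by $O(|J(0)|)$ in the future. So every periodic solution is stable. None is isolated, so none is asymptotically stable. This proves assertion 3. ∎
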